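\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\eps}{\varepsilon}

\title[The $1$-factorization and Hamilton decomposition conjectures]
{A short proof of the $1$-factorization and Hamilton decomposition conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n$ be large and let $G$ be a $D$-regular graph on $n$ vertices with
$D\ge n-2\lfloor n/4\rfloor-1$ and edge-connectivity $\lambda$. We give a short
proof that $G$ decomposes into $\lfloor\lambda/2\rfloor$ Hamilton cycles and
$D-2\lfloor\lambda/2\rfloor$ perfect matchings. This contains two theorems of
Csaba, K\"uhn, Lo, Osthus and Treglown: the $1$-factorization conjecture and the
Hamilton decomposition conjecture for large graphs. The proof needs only
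classical graph theory and standard concentration inequalities. It uses neither
the regularity lemma nor the decomposition theory of robust expanders.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and results}

The $1$-factorization conjecture was formulated by Chetwynd and Hilton~\cite{CH},
and the Hamilton decomposition conjecture is due to Nash-Williams~\cite{NW}.
Csaba, K\"uhn, Lo, Osthus and Treglown settled both for large graphs in four
papers, later combined into the memoir~\cite{CKLOT}.

\begin{thm}\label{thm:fact}
For all sufficiently large even $n$, every $D$-regular graph on $n$ vertices with
$D\ge2\lceil n/4\rceil-1$ decomposes into perfect matchings.
\end{thm}

\begin{thm}\label{thm:ham}
For all sufficiently large $n$, every $D$-regular graph on $n$ vertices with
$D\ge\lfloor n/2\rfloor$ decomposes into Hamilton cycles and at most one perfect
matching.
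\end{thm}

We prove the following common generalization. It is Theorem~1.3 of K\"uhn, Lo and
Osthus~\cite{KLO}, without the assumption that $G$ is close to two disjoint cliques.

\begin{thm}\label{thm:main}
For all sufficiently large $n$, every $D$-regular graph $G$ on $n$ vertices with
$D\ge n-2\lfloor n/4\rfloor-1$ decomposes into $\lfloor\lambda/2\rfloor$ Hamilton
cycles and $D-2\lfloor\lambda/2\rfloor$ perfect matchings, where $\lambda\le D$ is
the size of a minimum cut of $G$.
\end{thm}

For even $n$ the degree bounds of Theorems~\ref{thm:fact} and~\ref{thm:main} agree,
and a Hamilton cycle splits into two perfect matchings. This gives
Theorem~\ref{thm:fact}. Since $Dn$ is even, the bound in Theorem~\ref{thm:ham}
implies the one in Theorem~\ref{thm:main}. It also implies $\lambda=D$, because a
cut whose smaller side has $b\le D$ vertices contains at least $b(D+1-b)\ge D$
edges. This gives Theorem~\ref{thm:ham}.

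\subsection{Overall structure of the argument}

As in~\cite{CKLOT}, there are three cases:
\begin{itemize}
\item[(1)] any two vertices of $G$ are joined by many paths of length three;
\item[(2)] $G$ is almost bipartite;
\item[(3)] $G$ is close to two disjoint cliques.
\end{itemize}
In (2) and (3) a few edges do not fit the structure. We distribute them among small
linear forests, one for each future Hamilton cycle (Section~\ref{sec:forests}).
A single result, Lemma~\ref{lem:complete}, then extends these forests to a Hamilton
decomposition in all three cases.

To prove that lemma, we split the vertices into a bounded number of small pairs
$(X_g,Y_g)$ and arrange that the last uncovered edges form a regular bipartite graph
on each pair. K\H onig's theorem splits these graphs into perfect matchings. Each
matching is added to a path system prepared in advance, which gives a $2$-factor.
We have no control over the matching, but every cycle of the $2$-factor must contain
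one of the prepared paths. These paths carry copies of $K_{2,3}$ shared with a
Hamilton cycle, and exchanging edges within the copies merges all the cycles. Whenever
a forest has to be extended to a Hamilton cycle, we use one approximate
decomposition lemma (Lemma~\ref{lem:approx}).

\subsection{Contribution of the current paper}

The proof in~\cite{CKLOT} takes over 160 pages, and it relies on the 85-page work of
K\"uhn and Osthus~\cite{KO} on robust expanders. We use no result from either.
Lemma~\ref{lem:complete} does not require its forests to be localized, and nothing
has to be removed from $G$ before they are chosen. As a result the three
decomposition lemmas of~\cite{KLO}, and the distinction between critical and
non-critical graphs, are no longer needed, and we do not reprove them.
Section~\ref{sec:cliques} takes their place.

Chen, Folz and Shan~\cite{CFS} recently proved the overfull conjecture for large
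graphs, which gives another proof of Theorem~\ref{thm:fact}. They colour the edges
outside some dense components and then realize prescribed palettes inside them,
under a condition on walks that resembles our notion of a linked graph. Their
theorem concerns edge colourings and does not give Theorems~\ref{thm:ham}
or~\ref{thm:main}.

Several ideas below come from earlier work. Setting aside an absorbing graph before
an approximate decomposition is the strategy of~\cite{KO}. That paper also merges
cycles by prepared switches, as do Lang, Piga and Sanhueza-Matamala~\cite{LPS} for
hypergraphs. Finishing with K\H onig's theorem goes back at least to Perkovi\'c and
Reed~\cite{PR}. Pushing the leftover into the parts of a partition is a technique of
Barber, K\"uhn, Lo and Osthus~\cite{BKLO}. Cheng, Glock and Lane~\cite{CGL} use it for
$1$-factorizations of hypergraphs, and they too reserve edges of every type.
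Lemma~\ref{lem:approx} combines a construction of linear forests used by Ferber, Fox
and Jain~\cite{FFJ} with absorption in the style of R\"odl, Ruci\'nski and
Szemer\'edi~\cite{RRS}. The use of Hall's theorem at exceptional vertices and the
pairing of odd matchings are adapted from~\cite{KLO}.

\section{Notation and tools}

\subsection{Notation}

Throughout, $V$ is a set of $n$ vertices. We write $G+H$, $G-H$ and $G\cap H$ for the
union, difference and intersection of edge sets, and $G-Z$ for the deletion of a
vertex set $Z$. A \emph{linear forest} $F$ is a graph on $V$ whose components are
paths, possibly trivial. A vertex $v$ counts as an \emph{end} of $F$ with multiplicity
$2-d_F(v)$, and $F$ \emph{touches} $v$ if $d_F(v)>0$. We call the indices of a list
$F_1,\dots,F_k$ of forests \emph{colours}.

The notation $x=y\pm z$ means $|x-y|\le z$, and $\alpha\ll\beta$ means that $\alpha$ is
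positive and sufficiently small in terms of $\beta$. We ignore rounding where it has
no effect.

\subsection{Tools}

We use the theorems of Euler, Hall, Tutte and Dirac (see~\cite{West}), and the fact
that a $K_{2,3}$-free graph on $n$ vertices has $O(n^{3/2})$ edges~\cite{KST}.
The next statement combines the edge-colouring theorems of Vizing and K\H onig with
an observation of McDiarmid and de Werra (see~\cite{West}).

\begin{prop}\label{prop:colour}
If $\Delta(G)<k$, or if $G$ is bipartite and $\Delta(G)\le k$, then $G$ decomposes
into $k$ matchings whose sizes differ by at most one.
\end{prop}

\begin{prop}[see~\cite{McD}]\label{prop:conc}
Let $X$ be a function of independent random variables, where changing the $i$th
variable changes $X$ by at most $a_i$. Then
$\mathbb P(|X-\mathbb EX|\ge x)\le2\exp(-2x^2/\sum a_i^2)$.
If instead $X$ is a function of independent uniform permutations of at most $n$ points
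in total, and each transposition changes $X$ by at most $a$, then this probability is
at most $2\exp(-x^2/(2na^2))$.
\end{prop}

\begin{prop}\label{prop:pm}
If $D\ge n/2-1$ is odd, then every $D$-regular graph $G$ on $n$ vertices has a perfect
matching.
\end{prop}

\begin{proof}
Suppose not. As $n$ is even, Tutte's theorem gives a set $S$ such that $G-S$ has at
least $|S|+2$ odd components. A component of order $b\le D$ sends at least
$b(D+1-b)\ge D$ edges to $S$, so there are at most $|S|$ of these. Hence two odd
components have order at least $D+1\ge n/2$. Both then have order exactly $D+1$,
which is even, a contradiction.
\end{proof}

\section{Patterns, linked graphs and admissible forests}\label{sec:def}

A \emph{block} is a complete graph or a complete bipartite graph with at least one
edge. A \emph{pattern} $K$ is a union of vertex-disjoint blocks with $V(K)\subseteq V$.
A spanning subgraph $G$ of $K$ is \emph{$\nu$-linked in $K$} if, for every edge $uv$
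of $K$, it contains at least $\nu n^2$ paths of length three from $u$ to $v$. Such a
graph has minimum degree at least $\nu n$. Deleting $x$ other vertices, or a subgraph
of maximum degree $x$, destroys at most $3xn$ of these paths.

If edges are selected independently at random, then the number of these paths with a
specified selection outcome is concentrated to within $o(n^2)$. Indeed, an edge at
$u$ or $v$ lies on at most $n$ of them and any other edge on at most two, so
Proposition~\ref{prop:conc} applies with $\sum a_i^2=O(n^3)$.

A linear forest $F$ is \emph{$K$-admissible} if the following hold.
\begin{itemize}
\item[(A1)] All ends of $F$ lie in $V(K)$. Each block contains an even number of them,
and in a bipartite block the two classes contain equally many.
\item[(A2)] The following multigraph is connected: its vertices are the blocks, and
each path of $F$ gives an edge (possibly a loop) between the blocks containing its ends.
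\end{itemize}
Adding an edge of $K$ to $F$ preserves (A1), provided the result is a linear forest. It
also preserves (A2) if one of its endvertices was isolated. Adding any edge between
two isolated vertices preserves (A2).

The multigraph in (A2) is Eulerian. So the paths of an admissible forest can be
oriented and ordered cyclically in such a way that each path stops in the block where
the next one starts. We call this a \emph{tour}. Omitting the trivial paths gives a
tour of the non-trivial ones.

\section{Approximate decompositions}

In the following lemma the forests need not be edge-disjoint or lie in $G$.

\begin{lemma}\label{lem:approx}
Suppose that $1/n\ll\eps\ll\nu\le1$. Let $G$ be $\nu$-linked in a pattern $K$, with
$d_G(v)=d\pm\eps n$ for all $v\in V(K)$. Let $F_1,\dots,F_k$ be $K$-admissible linear
forests such that
\begin{itemize}
\item[(i)] $2k\le d-\nu n$;
\item[(ii)] each $F_c$ has at most $\eps n$ edges;
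\item[(iii)] each vertex of $K$ is touched by at most $\eps n$ of the $F_c$.
\end{itemize}
Then $G$ has edge-disjoint subgraphs $H_1,\dots,H_k$ such that $H_c$ is edge-disjoint
from $F_c$ and $F_c+H_c$ is a Hamilton cycle on $V$, for every $c$.
\end{lemma}

\begin{proof}
We first reduce to a single block. Join consecutive paths in a tour of $F_c$ by
\emph{virtual} edges to obtain a Hamilton cycle on $V$. Consider a block with vertex
set $U$. Since $|U|\ge\nu n$, it contains virtual edges. Delete them, and suppress all
vertices outside $U$. This leaves a linear forest $F'_c$ on $U$ which has the same
degrees on $U$ as $F_c$, and so is admissible for the block. If $F'_c+H$ is a Hamilton
cycle on $U$, then replacing the virtual edges in $U$ by $H$ again gives a Hamilton
cycle on $V$. We can therefore treat the blocks one after another. Replacing $\eps$
by $\eps/\nu$, we assume from now on that $K$ is a single block on $V$.

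Put $\mu:=\nu^3/50$ and choose $\eta$ with $\eps\ll\eta\ll\nu$.

\medskip\noindent\textbf{Step 1: A reservoir and a partition.}
Form $R\subseteq G$ by selecting each edge with probability $\nu/4$, and let $G':=G-R$.
For $uv\in E(K)$, let $E_{uv}$ be the set of edges $ab$ of $G'$ which can be labelled so
that $ua,vb\in E(R)$. With high probability $|E_{uv}|\ge\mu n^2$ for all $uv\in E(K)$,
and all degrees in $G'$ are $d'\pm2\eps n$, where $d':=(1-\nu/4)d\ge2k+\nu n/2$.
Fix such an $R$.

Let $\ell:=2\lfloor n^{1/10}\rfloor$. Assign the vertices independently and uniformly
to parts $V_1,\dots,V_\ell$. By Proposition~\ref{prop:conc} we may assume that
\begin{itemize}
\item every part has at most $2n/\ell$ vertices, and each $F_c$ touches at most
$3\eps n/\ell$ of them;
\item every vertex has $(d'\pm3\eps n)/\ell$ neighbours in $G'$ in every part;
\item every $E_{uv}$ has at least $\mu n^2/\ell^2$ edges between any two parts.
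\end{itemize}
Let $\Delta:=\lfloor(d'+3\eps n)/\ell\rfloor$. Then $\Delta\le n/\ell$ and
$\ell\Delta/2\ge k$. Add dummy colours with empty forests so that there are exactly
$\ell\Delta/2$ colours. The dummy colours will be ignored in Step~3.

\medskip\noindent\textbf{Step 2: Almost spanning forests.}
Walecki's paths $(j,j+1,j-1,j+2,\dots,j+\ell/2)$, for $1\le j\le\ell/2$, decompose the
complete graph on $\mathbb Z_\ell$. An index occupies any given position in at most one
of them. Assign $\Delta$ colours to each path. The \emph{layers} of a colour are the
parts $V_i$, numbered in the order of its path.

For each edge $ii'$ of each path, decompose $G'[V_i,V_{i'}]$ into $\Delta$ matchings.
Give these to the colours of that path by a uniformly random bijection, independently
for all $ii'$. The edges of colour $c$ form a linear forest. Obtain $L_c$ from it by
deleting the at most $4\eps n$ edges which meet a vertex touched by $F_c$.

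Let $h:=\lfloor\eta\ell\rfloor$. An edge of $L_c$ between layers $2i-1$ and $2i$, where
$i\le h$, is a \emph{connector}. A vertex is \emph{loose} for $c$ if its degree in $L_c$
is less than two. We claim that with high probability the following hold for all $c$.
\begin{itemize}
\item[(L1)] At most $\sqrt\eps n$ vertices are loose for $c$.
\item[(L2)] Each vertex is loose for at most $12\eps n$ colours.
\item[(L3)] Each $E_{uv}$ contains at least $\mu\eta n/2$ connectors of $L_c$, and at
least $\mu n/2$ edges of $L_c$ which avoid the first $2h$ layers.
\end{itemize}
Each random count below is a sum of at most $\ell$ independent terms in $[0,2n/\ell]$.
So it is within $\eps n$ of its mean with probability at least $1-2e^{-\eps^2\ell/2}$,
which allows a union bound.

The expected number of edges of colour $c$ is at least $(n-2n/\ell)(1-12\eps/\nu)$.
Thus $e(L_c)\ge n-20\eps n/\nu$, which gives (L1). Between two consecutive layers, the
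expected number of edges of colour $c$ in $E_{uv}$ is at least
$\mu n^2/(\ell^2\Delta)\ge\mu n/\ell$. This gives (L3).

For (L2), fix a vertex $v$. It is touched by at most $\eps n$ forests $F_c$, and it lies
in the first or last layer of at most $2\Delta$ colours. Among the matchings at its
part, at most $6\eps n$ miss it. It remains to count the edges $vw$ which receive a
colour $c$ such that $F_c$ touches $w$. Each of the $\Delta$ relevant forests touches at
most $3\eps n/\ell$ vertices of a given part, and an edge receives a given colour with
probability $1/\Delta$. So this count has mean at most $3\eps n$, and is at most
$4\eps n$. This proves (L2).

Obtain $T_c$ from $F_c+L_c$ by deleting the edges of $L_c$ between layers $2i$ and
$2i+1$ for all $i\le h$. Then $T_c$ is a linear forest satisfying (A1), and each
connector is one of its components. Call the other components \emph{main paths}.
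Every end of a main path is loose or lies in layer $2h+1$. Hence each colour has at
most $2\sqrt\eps n$ main paths, and each vertex is an end of a main path for at most
$13\eps n$ colours. Also, each colour has at most $2\eta n$ connectors, and each vertex
lies in a connector for at most $2h\Delta\le2\eta n$ colours.

\medskip\noindent\textbf{Step 3: Closing the cycles.}
Orient the main paths of $T_c$ and order them cyclically so that the last vertex $u$ of
each and the first vertex $v$ of the next form an edge of $K$. If $K$ is bipartite, this
is possible because by (A1) the two classes contain both ends of equally many paths.
Call these pairs $uv$ \emph{requests}. In the first round we serve each request of each
colour $c$ with its own connector $ab\in E_{uv}$ of that colour, by adding the edges
$ua,vb$ of $R$. This joins the main paths of $T_c$ into one cycle.

In the second round the requests of colour $c$ are its unused connectors $uv$. We serve
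each with its own edge $ab\in E_{uv}\cap E(L_c)$ avoiding the first $2h$ layers, by
replacing $ab$ with the path $auvb$. This yields a Hamilton cycle containing $F_c$.

It remains to do this without using an edge of $R$ twice. Let $\delta:=2\sqrt\eps$ in
the first round and $\delta:=2\eta$ in the second. In either round, each colour has at
most $\delta n$ requests and each vertex lies in at most $\delta n$ requests. Serve them
greedily, avoiding the vertices which already lie in $\sqrt\delta n$ serving edges of
the current round. There are at most $\sqrt\delta n$ such vertices. At every vertex at
most $2\sqrt\delta n$ edges of $R$ are used, including those from an earlier round.
So for a request $uv$ we must avoid at most $5\sqrt\delta n$ vertices and $\delta n$
previous serving edges. This excludes at most $11\sqrt\delta n$ edges of $L_c$, and by
(L3) a choice remains in both rounds.
\end{proof}

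\section{Extending forests to a Hamilton decomposition}

In this section $K$ is one of the following patterns, where $A,B$ is a partition of $V$:
\begin{itemize}
\item[(K1)] the complete graph on $V$;
\item[(K2)] the complete bipartite graph with classes $A$ and $B$;
\item[(K3)] the union of the complete graphs on $A$ and on $B$.
\end{itemize}
A linear forest is \emph{plain} if its edges form a matching which is empty in case
(K1), lies inside $A$ in case (K2), and consists of $AB$-edges in case (K3).

\begin{lemma}\label{lem:complete}
Suppose that $1/n\ll\eps\ll\nu\le1$. Let $G$ be a $2k$-regular graph on $V$ which is
decomposed into a graph $G_0\subseteq K$ and $K$-admissible linear forests
$F_1,\dots,F_k$. Let $Z\subseteq V$, and suppose that
\begin{itemize}
\item[(i)] each $F_c$ has at most $\eps n$ edges, and at least $\nu n$ of the $F_c$ are plain;
\item[(ii)] $|Z|\le\eps n$, $Z$ is independent in $G_0$, and
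$\sum_cd_{F_c}(v)\le\eps n$ for all $v\notin Z$;
\item[(iii)] $K-Z$ has a perfect matching, and $G_0-Z$ is $\nu$-linked in $K-Z$.
\end{itemize}
Then $G$ decomposes into Hamilton cycles $C_1,\dots,C_k$ with $F_c\subseteq C_c$ for all $c$.
\end{lemma}

The rest of the section proves this lemma. Choose an even integer $m$ and constants with
\[
\eps\ll\beta\ll\tau\ll\rho\ll1/m\ll\nu ,
\]
such that $r:=\rho n$ and $t:=\tau n$ are integers. Steps 1--3 are preparatory, and
Step~4 builds the absorbers. Steps 5 and 6 cover all other edges except for an
$r$-regular bipartite graph on each of $m$ pairs of sets, and then apply the absorbers.

\subsection{Step 1: Choosing the pairs and the colours}

Partition $V\setminus Z$ at random into \emph{parts} $X_1,Y_1,\dots,X_m,Y_m$ of fixed
sizes, and put $W_g:=X_g\cup Y_g$. In case (K2) we take $X_g\subseteq A$ and
$Y_g\subseteq B$. In case (K3) half of the $W_g$ lie in $A$ and half in $B$. By (iii) we
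can require $|X_g|=|Y_g|$, and we take the sizes as equal as possible within each block.
So each part is a proportion $\theta\pm o(1)$ of the set it is drawn from, where
$\theta:=1/(2m)$ in case (K1) and $\theta:=1/m$ otherwise. In particular $|W_g|\le3n/m$.

Let $K^*\subseteq K$ be the pattern whose blocks are the complete bipartite graphs
between $X_g$ and $Y_g$. The \emph{type} of an edge outside $Z$ is the unordered pair of
parts containing its endvertices (these two parts may coincide). In case (K3), every
plain forest $F_c$ has an edge by (A2), and we fix one such edge $e_c$ in advance.
We may assume the following.
\begin{itemize}
\item[(P1)] $G_0\cap K^*$ is $\rho$-linked in $K^*$, and its degrees are $2\theta k\pm3\eps n$.
\item[(P2)] $G_0$ has at least $\rho n^2$ edges of every type that occurs in $K$.
\item[(P3)] In case (K3), each $W_g$ is disjoint from at least $\nu n/2$ of the edges $e_c$.
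\end{itemize}
Indeed, the degrees in $G_0-Z$ are $2k\pm2\eps n$, and two given vertices land in two
given parts available to them with probability $\theta^2\pm o(1)$. So (P1) and (P2) hold
with high probability by Proposition~\ref{prop:conc}. For (P3), let $w(v)$ be the number
of edges $e_c$ at $v$. By (ii), $\sum_{v\in W_g}w(v)$ has mean at most $3n/m$ and variance
at most $\sum_{v\notin Z}w(v)^2\le\eps n^2$. By Chebyshev's inequality, (P3) fails with
probability at most $16m\eps/\nu^2<1/2$.

For each $g$ choose $r$ colours with plain forests and call them \emph{$g$-final}. We use
different colours for different $g$, and in case (K3) we require that $e_c$ avoids $W_g$.
Give each final colour its own further colour, called its \emph{host}. Call $t$ of the
remaining colours \emph{late}, and call all others \emph{early}.

\subsection{Step 2: Covering the edges at $Z$}

Consider each $z\in Z$ in turn. Give colour $c$ exactly $2-d_{F_c}(z)$ \emph{slots}. As $G$
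is $2k$-regular, the total number of slots is $f:=d_{G_0}(z)$, and $f\ge\nu n$ because of
the plain forests. A neighbour $w$ of $z$ in $G_0$ \emph{fits} a slot of colour $c$ if $w$
is isolated in the current forest $F_c$ and, when $c$ is $g$-final, $w\notin W_g$.

Each slot is unsuitable for at most $6\eps n+3n/m<f/2$ neighbours. Each neighbour lies
outside $Z$, so it is unsuitable for at most $2(2\eps n+r)<f/2$ slots. By Hall's theorem we
can match the neighbours to slots which they fit. Move each edge $zw$ from $G_0$ to the
forest of the corresponding slot.

After this, every vertex of $Z$ has degree two in every forest. From now on we write $K$
and $G_0$ for $K-Z$ and $G_0-Z$. The forests are $K$-admissible and have at most $3\eps n$
edges each, and $\sum_cd_{F_c}(v)\le2\eps n$ for $v\notin Z$. Since the forest of a
$g$-final colour $c$ was plain and gained no edges at $W_g$, it has the following properties.
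\begin{itemize}
\item[(F1)] No vertex of $W_g$ has degree two in $F_c$, and no non-trivial path of $F_c$
has one end in $Y_g$ and the other in $W_g$.
\item[(F2)] In case (K3), the path $P_c$ of $F_c$ containing $e_c$ has one end in $A$, one
end in $B$ and no end in $W_g$.
\end{itemize}

\subsection{Step 3: Reserving edges}

Form $R$ by selecting each edge of $G_0\cap K^*$ with probability
$(r+2t-4\beta n)/(2\theta k)$, which lies in $[\rho,1]$. Form $S$ by selecting each edge of
$G_0-K^*$ with probability $\beta$. By (P1), (P2) and Proposition~\ref{prop:conc} we may
assume the following, where $\sigma:=2\beta k(1-\theta)\le\beta n$.
\begin{itemize}
\item[(R1)] $R$ is $(\rho^4/2)$-linked in $K^*$, and its degrees are $r+2t-4\beta n\pm4\eps n$.
\item[(R2)] The degrees in $S$ are $\sigma\pm\eps n$, and $S$ has at least $2\beta^2n^2$ edges
of every type that occurs in $K-K^*$.
\end{itemize}

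\subsection{Step 4: Constructing the absorbers}

Call an edge of $G_0-R-S$ \emph{available} if it has not yet been used. For each $g$-final
colour $c$ in turn, with host $c'$, we use available edges to extend $F_c$ and $F_{c'}$ to
edge-disjoint graphs $Q_c$ and $C_{c'}$ with the following properties.
\begin{itemize}
\item[(Q1)] $C_{c'}$ is a Hamilton cycle. In $Q_c$ the vertices of $W_g$ have degree one and
all other vertices have degree two.
\item[(Q2)] Let $N$ be any perfect matching between $X_g$ and $Y_g$ which is edge-disjoint from
$Q_c+C_{c'}$. Then $Q_c+N+C_{c'}$ decomposes into two Hamilton cycles, one containing $F_c$
and the other containing $F_{c'}$.
\end{itemize}
This step uses at most $4mr$ edges at any vertex. So the available graph always is
$(\nu/2)$-linked in $K$ and has degrees $2k\pm n/m$. It follows that we can do either of
the following with available edges, while avoiding any $\nu n/20$ other vertices:
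join two given vertices of a block by a path of length three or four, or find a copy of
$K_{2,3}$ in a given block.

A \emph{switch} is a copy of $K_{2,3}$ with classes $\{a,y\}$ and $\{x,w,b\}$. It can be
decomposed in the following two ways:
\begin{equation}\label{eq:switch}
\{xy,ab\}\ \text{ and the path } xawyb;\qquad\quad
\{xa,yb\}\ \text{ and the path } xywab.
\end{equation}
The two paths have the same vertices and the same ends.

Let $N_0$ be any perfect matching of $K^*$ between $X_g$ and $Y_g$; it need not lie in $G$.
By (F1) and (F2), $F_c+N_0$ is a $K$-admissible linear forest. It has at most $2n/m$ edges.
Take a tour of its non-trivial paths. Each \emph{gap} between consecutive paths lies in one
block. Number the gaps within each block arbitrarily, and for any two gaps with consecutive
numbers choose a switch in that block. We make these switches vertex-disjoint, and we avoid
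all vertices touched by $F_c+N_0$ or $F_{c'}$. Assign the edge $xy$ of each switch to the
first of its two gaps, and the edge $ab$ to the second. Set its other four edges aside for
the host.

Now close each gap by a path in its block, called a \emph{link}, which passes through the
at most two edges assigned to that gap. This takes at most three connecting paths of length
three or four per gap, and we choose their interiors to be new vertices. We obtain a cycle
which contains all edges of $F_c+N_0$ and has at most $30n/m$ edges.

In each block, delete one edge which lies on a link but not in a switch. The resulting linear
forest is $K$-admissible: it arises from $F_c$ by adding edges of $K$, and in case (K3) it has
two paths from $A$ to $B$. Apply Lemma~\ref{lem:approx} to this single forest and the available
graph, with $30/m$ and $\nu/2$ in place of $\eps$ and $\nu$. Each deleted edge is replaced by a
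path through all remaining vertices of its block, which we regard as part of the link. We now
have a Hamilton cycle, and we obtain $Q_c$ from it by removing $N_0$.

Next add the path $xawyb$ of every switch to $F_{c'}$. This gives a $K$-admissible forest with
at most $30n/m$ edges. In the same way, Lemma~\ref{lem:approx} extends it to a Hamilton cycle
$C_{c'}$. So (Q1) holds.

To check (Q2), consider the $2$-factor $Q_c+N$. Since $Q_c$ is a forest, each cycle of this
$2$-factor contains an edge of $N$. It therefore contains a path of $Q_c$ starting in $Y_g$,
and by (F1) this path contains a link. Go through the switches one by one. Whenever $xy$ and
$ab$ lie on different cycles of the current $2$-factor, pass from the first decomposition
in~\eqref{eq:switch} to the second. This merges the two cycles, and the host remains a Hamilton
cycle. Cycles are never split, so in the end the vertices of all links in a block lie on one
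cycle. In case (K3), the links at the two ends of $P_c$ lie in different blocks but on the same
path of $Q_c$. Hence only one cycle is left. No edge of $F_c$ or $F_{c'}$ has moved, so (Q2) holds.

\subsection{Step 5: The early colours}

Let $k_1$ be the number of early colours. By (Q1), every $v\notin Z$ has exactly $2k_1+2t+r$
edges outside the graphs built in Step~4. At most $2\eps n$ of these lie in forests. So by (R1)
and (R2), the available graph has degrees
\[
2k_1+4\beta n-\sigma\pm7\eps n .
\]
Apply Lemma~\ref{lem:approx} to this graph, with $7\eps$ and $\beta$ in place of $\eps$ and $\nu$.
This extends the early forests to edge-disjoint Hamilton cycles.

Let $L$ consist of all edges of $G_0$ which are still unused, including $R$ and $S$. Then
\begin{equation}\label{eq:left}
d_L(v)+\sum_{c\text{ late}}d_{F_c}(v)=r+2t\qquad\text{for all }v\notin Z.
\end{equation}
Put $J:=L-K^*$. Then $S\subseteq J\subseteq L-R$, and so $\Delta(J)\le5\beta n$ by (R1).

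\subsection{Step 6: The late and final colours}

We will move all edges of $J$ into the late forests and make these $K^*$-admissible. For a
graph $H$ put
\[
\delta_g(H):=\sum_{v\in Y_g}d_H(v)-\sum_{v\in X_g}d_H(v),
\]
and call $H$ \emph{level} if $\delta_g(H)=0$ for all $g$. A late forest satisfies (A1) for $K^*$
if and only if it is level.

Consider a late colour $c$. For each $g$, list $|\delta_g(F_c)|$ copies of $X_g$ if
$\delta_g(F_c)>0$, and that many copies of $Y_g$ otherwise. By (A1) for $K$, an even number of
listed parts lie in each block of $K$, and in case (K2) equally many lie in $A$ and in $B$. So we
can pair up the listed parts to form types which occur in $K-K^*$. Whenever $W_g$ and $W_{g+1}$ lie
in the same block of $K$, also take the types $X_gY_{g+1}$ and $Y_gX_{g+1}$. This gives at most
$4\eps n$ types, counted with multiplicity.

By (R2), we can greedily find a matching of unused edges of $S$ with these types which avoids the
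vertices touched by $F_c$. Move it from $J$ to $F_c$. Now $F_c$ is level. It also satisfies (A2) for
$K^*$, by the extra types and by (A2) for $K$. Do this for all late colours. Every type in $J$ still
occurs at least $\beta^2n^2$ times. Moreover, $J$ is now level by~\eqref{eq:left}, since the late
forests and all subgraphs of $K^*$ are level.

\medskip\noindent\textbf{Claim.} \emph{$J$ decomposes into level matchings with at most $2m$ edges each.}

\smallskip\noindent
Call $X_g$ and $Y_g$ partners. In a non-empty level graph, pair the incidences of edges with $X_g$
with those with $Y_g$, for each $g$. Following this pairing gives a cyclic sequence of distinct
oriented edges, each starting in the partner of the part where the previous one stops. In a shortest
such sequence no two edges start in the same part. So it forms a level graph with at most $2m$ edges.
By repeating this, we decompose $J$ into level \emph{pieces} with at most $2m$ edges each.

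Choose such a decomposition with the fewest pairs of adjacent edges lying in a common piece. Suppose
that an edge $e$ is adjacent to another edge of its piece $Q$. The pieces sharing a vertex with $Q$
have at most $8m^2n$ edges in total. So some edge $e'$ of the same type as $e$ lies in a piece which
is vertex-disjoint from $Q$. Exchanging $e$ and $e'$ keeps both pieces level and reduces the number
of adjacent pairs. This contradiction proves the claim.

\medskip
Add these matchings one at a time, each to a late forest which has fewer than $t$ edges and touches
none of its vertices. To see that this is possible, note that a vertex outside $Z$ is never touched by
more than $6\beta n$ late forests, and that the late forests never have more than $4\beta n^2$ edges in
total. So at most $24m\beta n+4\beta n^2/t<t$ forests are excluded.

The late forests are still $K^*$-admissible, and each has at most $2t$ edges. By (R1) we can apply
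Lemma~\ref{lem:approx} to $R$ and $K^*$, with $2\tau$ and $\rho^4/2$ in place of $\eps$ and $\nu$.
This extends the late forests to edge-disjoint Hamilton cycles.

All edges which remain lie in $K^*$. By~\eqref{eq:left} they form an $r$-regular bipartite graph on
each $W_g$. Decompose this graph into $r$ perfect matchings, and give one to each $g$-final colour.
Applying (Q2) to every final colour completes the proof of Lemma~\ref{lem:complete}. \qed

\section{Constructing the forests}\label{sec:forests}

\subsection{The three cases}

\begin{lemma}\label{lem:cases}
Suppose that $1/n\ll\gamma\ll1$, and let $G$ be a $D$-regular graph on $V$ with $D\ge n/2-1$. Then one
of the following holds.
\begin{itemize}
\item[(1)] $G$ is $\gamma^2$-linked in the complete graph on $V$.
\item[(2)] Some partition $A,B$ of $V$ satisfies $e(A)+e(B)\le15\gamma n^2$.
\item[(3)] Some partition $A,B$ of $V$ satisfies $|A|,|B|\ge n/4$ and $e(A,B)\le15\gamma n^2$.
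\end{itemize}
\end{lemma}

\begin{proof}
Suppose that (1) fails for two vertices with neighbourhoods $A$ and $T$, and put $B:=V\setminus A$.
Then at most $2\gamma^2n^2$ pairs in $A\times T$ are adjacent.

If $|A\cap T|\ge\gamma n$, then some vertex of $A\cap T$ has at most $4\gamma n$ neighbours in $A\cup T$.
So $|A\cup T|\le n-D+4\gamma n$, and hence $|A\setminus T|\le5\gamma n$. It follows that
$e(A)\le7\gamma n^2$. By regularity $e(B)-e(A)=D(n-2D)/2\le n$, so (2) holds.

If $|A\cap T|<\gamma n$, then $|A|=D\le(1+\gamma)n/2$ and $|B\setminus T|\le2\gamma n$. So
$e(A,B)\le4\gamma n^2$, and (3) holds.
\end{proof}

\subsection{The almost bipartite case}

\begin{lemma}\label{lem:bip}
Suppose that $1/n\ll\eps\ll1$ and $k\ge n/4-1$. Let $G$ be a $2k$-regular graph on $V$ such that
$e(A)+e(B)\le\eps n^2$ for some partition $A,B$ of $V$. Then $G$ has a Hamilton decomposition.
\end{lemma}

\begin{proof}
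Choose the partition to minimize $e(A)+e(B)$, with $s:=|A|-|B|\ge0$. Then $G[A]$ and $G[B]$ have
maximum degree at most $k$. By regularity $e(A)-e(B)=sk$, so $s\le5\eps n$. Let $K$ be as in (K2).
A linear forest $F$ is $K$-admissible precisely when $e_F(A)-e_F(B)=s$.

Use Proposition~\ref{prop:colour} to decompose $G[A]$ into $k+1$ matchings of almost equal sizes. Since
$e(A)\ge s(k+1)-s$, at most $s$ of them have fewer than $s$ edges. So $G[A]$ contains $\lfloor k/3\rfloor$
edge-disjoint matchings of size exactly $s$. These will be the plain forests.

Put $k':=k-\lfloor k/3\rfloor$, and let $H$ be either $G[B]$ or the rest of $G[A]$. The set $T$ of vertices
of degree more than $k/2$ in $H$ has size less than $k/2$. Split each vertex of $T$ into two copies of degree
at most $\lceil k/2\rceil$, keeping the edges inside $T$ on the first copies. Decompose the resulting graph
into $k'$ matchings whose sizes differ by at most one, and identify the copies again. Each matching becomes a
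linear forest with at most $7\eps n$ edges: only vertices of $T$ can have degree two, and the edges inside
$T$ still form a matching. The edge counts of the two graphs $H$ differ by exactly $sk'$. So their forests
can be paired up to give $k'$ admissible forests.

Let $Z$ consist of the vertices with at least $\sqrt\eps n$ neighbours on their own side. Enlarge it so that
$|A\setminus Z|=|B\setminus Z|$ and $|Z|\le5\sqrt\eps n$. Decompose $G[A\cap Z,B\cap Z]$ into $|Z|$ matchings,
and add each of them to a different plain forest. This creates no cycle, since the vertices of $B$ get degree
at most one. At least $n/20$ forests remain plain.

Let $G_0$ consist of the edges outside the forests. The graph $G_0-Z$ has minimum degree at least
$n/2-7\sqrt\eps n$ and classes of size at most $n/2$, so it is $(1/20)$-linked in $K-Z$. Now apply
Lemma~\ref{lem:complete} with $6\sqrt\eps$ and $1/20$ in place of $\eps$ and $\nu$.
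\end{proof}

\subsection{The two cliques case}\label{sec:cliques}

\begin{lemma}\label{lem:cliques}
Suppose that $1/n\ll\eps\ll1$ and $k\ge n/4-1$. Let $G$ be a $2k$-regular graph on $V$, and let $A,B$ be a
partition of $V$ with $|A|,|B|=n/2\pm4\eps n$. Suppose that
\begin{itemize}
\item[(i)] $G[A,B]$ is decomposed into matchings $M_1,\dots,M_k$ whose sizes lie in $[2,5\eps n]$ and differ
by at most one;
\item[(ii)] every edge of $G[A]+G[B]$ is vertex-disjoint from at least $k/3$ edges of $G[A,B]$.
\end{itemize}
Then $G$ decomposes into Hamilton cycles $C_1,\dots,C_k$ such that $C_c[A,B]=M_c$ whenever $e(M_c)$ is even.
\end{lemma}

\begin{proof}
Let $K$ be as in (K3). A linear forest is $K$-admissible if it has an even number of $AB$-edges and one of
them is a component, because then the number of its paths from $A$ to $B$ is even and positive.

Since $G$ has even degrees, $e(A,B)$ is even. So we can pair up the matchings of odd size. The two matchings
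in a pair have the same size, which is at least three. In each pair, choose one of the edges uniformly at
random and move it to the other matching. The matching which receives this edge becomes a linear forest in
which some old edge is still a component. So all $k$ resulting forests are admissible. Those which received
no edge are plain, and there are at least $k/2$ of them.

Let $e$ be an edge inside $A$ or $B$. At least $k/9$ of the original matchings have an edge disjoint from $e$.
This is clear if they all have at least three edges, and otherwise it follows from (ii). With probability at
least $1/3$, such a matching receives no edge and keeps an edge disjoint from $e$. So by
Proposition~\ref{prop:conc} we may assume that
\begin{equation}\label{eq:avoid}
\text{for every such $e$, at least $k/30$ plain forests have an edge disjoint from $e$.}
\end{equation}

Put $q:=\max_ce(M_c)$. Let $Z$ consist of the vertices of degree at least $\eps^{1/4}n$ in $G[A,B]$, together
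with at most two more vertices chosen to make $|A\setminus Z|$ and $|B\setminus Z|$ even. Then
$|Z|\le2q\eps^{-1/4}\le10\eps^{3/4}n$. Decompose $G[A\cap Z]$ and $G[B\cap Z]$ separately into matchings, at most
$|Z|$ in total. Cut these into matchings of size at most $\max\{1,\lfloor q/5\rfloor\}$, obtaining at most
$|Z|+5|Z|^2/q<k/30$ matchings.

Add each of these matchings $N$ to a different plain forest which has an edge disjoint from $V(N)$. If $e(N)=1$,
this is possible by~\eqref{eq:avoid}. Otherwise $q\ge10$ and $|V(N)|\le2q/5<q-2$, so any plain forest will do.
No cycle is created, since the vertices on the side opposite to $N$ have degree at most one. So the forests
remain admissible, and at least $n/20$ of them remain plain.

Let $G_0$ consist of the edges outside the forests. The graph $G_0-Z$ has minimum degree at least
$n/2-2\eps^{1/4}n$, so it is $(1/20)$-linked in $K-Z$. Apply Lemma~\ref{lem:complete} with $\eps^{1/4}$ and $1/20$
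in place of $\eps$ and $\nu$. Every $AB$-edge lies in a forest, and no $AB$-edge was added to or removed from a
matching of even size. This gives the last assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Put $k:=\lfloor D/2\rfloor$. The degree bound implies that $n\le2D+2$, with equality only if $D$ is odd. In
particular $k\ge n/4-1$. Every Hamilton cycle crosses every cut at least twice. So it suffices to decompose $G$
into perfect matchings and $h$ Hamilton cycles, where either $h=k$ or $G$ has a cut of size $2h$: in both cases
$h=\lfloor\lambda/2\rfloor$.

Choose $\gamma$ with $1/n\ll\gamma\ll1$, put $\eps:=15\gamma$ and apply Lemma~\ref{lem:cases}. In cases (1) and (2),
first remove a perfect matching if $D$ is odd, using Proposition~\ref{prop:pm}. In case (2) we then apply
Lemma~\ref{lem:bip}. In case (1) we apply Lemma~\ref{lem:complete} with the pattern (K1), $\nu=\gamma^2/2$, empty
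forests, and a set $Z$ of at most one vertex such that $n-|Z|$ is even.

So assume that (3) holds. Among the partitions with $|A|\ge|B|\ge n/4$, choose one which minimizes $f:=e(A,B)$.
Write $d^*(v)$ for the number of $AB$-edges at $v$. We have
\begin{equation}\label{eq:cut}
|B|(D+1-|B|)\le f\le\eps n^2,
\end{equation}
so $|A|,|B|=n/2\pm4\eps n$. Moving one vertex to the other side cannot decrease $f$, and hence $d^*(v)\le k$ for all $v$.

\medskip\noindent\textbf{Step 1: Enlarging a small cut.}
Suppose that $f<D$. Then~\eqref{eq:cut} forces $|A|=|B|=D+1$. So $D$ is odd, $|A|$ and $|B|$ are even, and $f=2h$
for some integer $h\le k$. Here $d^*(v)$ equals the number of non-neighbours of $v$ on its own side. The complements
of $G[A]$ and $G[B]$ therefore have $h$ edges each, and $d^*(v)\le h$ for all $v$. By Proposition~\ref{prop:colour},
$G[A,B]$ decomposes into $h$ matchings of size two.

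On each side, at least $2(k-h)$ vertices satisfy $d^*(v)=0$, and these vertices form a clique. Choose disjoint edges
$a_ia'_i$ in $A$ and $b_ib'_i$ in $B$ among them, for $i\le k-h$. Replace $a_ia'_i$ and $b_ib'_i$ by the
\emph{artificial} matching $\{a_ib_i,a'_ib'_i\}$. The new graph is $D$-regular, and its $AB$-edges are decomposed
into $k$ matchings of size two.

If $f\ge D$, we change nothing. In both cases we now let $G$, $f$ and $d^*$ refer to the resulting graph, so that
$2k\le f\le\eps n^2$ and $d^*(v)\le k$ for all $v$.

\medskip\noindent\textbf{Step 2: Removing a perfect matching.}
If $D$ is even, let $M$ be empty. If $D$ is odd, then $|A|\equiv|B|\equiv f\pmod2$. Let $z,z'$ be two vertices of $A$
with the largest values of $d^*$. We choose a perfect matching $M$ as follows. If $zz'$ is an edge, put it into $M$.
If $f$ is odd, also put in an $AB$-edge avoiding $z$ and $z'$, which exists since $f>2k$. At most $200\eps n$ vertices
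satisfy $d^*(v)\ge n/100$. Each has at least $k$ neighbours on its own side, so we can match those still uncovered
greedily within their sides. Dirac's theorem gives a perfect matching on the rest of each side.

The graph $G-M$ is $2k$-regular and has at least $2k$ edges between $A$ and $B$. So Proposition~\ref{prop:colour}
provides matchings as in Lemma~\ref{lem:cliques}(i). If the original cut had fewer than $D$ edges, then $M$ contains
no $AB$-edge, and we use the matchings from Step~1 instead.

\medskip\noindent\textbf{Step 3: Checking Lemma~\ref{lem:cliques}(ii).}
Let $uu'$ be an edge of $G-M$ inside a side $U\in\{A,B\}$. Put $x:=d^*(u)+d^*(u')$ and $y:=f-x$. As $M$ contains at most
one $AB$-edge, it suffices to show that $y\ge k/2$.

Suppose first that $p:=|U|-D-1\le0$. Each $v\in U$ has $d^*(v)+p$ non-neighbours in $U$. Counting the non-edges between
$\{u,u'\}$ and the rest of $U$ gives
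\[
x+2p\le y+(|U|-2)p\le y+2p .
\]
So $y\ge f/2\ge k$.

Otherwise $U=A$ and $|A|\ge D+2$. If $D$ is even, then $n\le2D+1$, so $|B|\le D-1$. By~\eqref{eq:cut} we get $f\ge2(D-1)$,
and hence $y\ge D-2$. If $D$ is odd, then $\{u,u'\}\ne\{z,z'\}$ by the choice of $M$. We may assume that
$u'\notin\{z,z'\}$ and $z'\notin\{u,u'\}$. Then $y\ge d^*(z')\ge d^*(u')$, and also $y\ge2k-k-d^*(u')$. Adding these
inequalities gives $y\ge k/2$.

\medskip
Lemma~\ref{lem:cliques} now decomposes $G-M$ into $k$ Hamilton cycles. If there are no artificial matchings, we are done.
Otherwise each artificial matching is the full set of $AB$-edges of one of these cycles. Restoring $a_ia'_i$ and $b_ib'_i$
turns this cycle into a cycle spanning $A$ and a cycle spanning $B$. As $|A|$ and $|B|$ are even, these split into two
perfect matchings of the original graph. The other $h$ Hamilton cycles are unchanged, and the original cut has size $2h$,
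as required. \qed

\end{document}
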